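\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}

\def\Hom{\operatorname{Hom}}
\def\vol{\operatorname{vol}}
\def\ii{\mathsf{i}}
\def\oo{\mathsf{o}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}
\title[Finite covers of hyperbolic $3$-manifolds]
{The exponential principle and finite covers of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{subgroup growth, exponential principle, multisort species,
hyperbolic $3$-manifolds, random covers, fully augmented links}
\subjclass[2020]{Primary 20E07; Secondary 05A15, 05A16, 57K32, 57M10}

\begin{abstract}
We determine the asymptotic number of subgroups of index $n$ in the
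fundamental groups of infinitely many closed hyperbolic $3$-manifolds.
These appear to be the first such manifolds for which even the factorial
growth rate is known. For every $g\ge30$ we obtain examples with
$(1+o(1))\,n\,(n!)^{g-1}$ subgroups of index $n$, and every rational
number occurs, modulo~$1$, as a growth rate. The proof combines a
two-sort exponential formula with estimates for the number of ways of
gluing covers along thrice-punctured spheres. We also find the growth
rate of every hyperbolic fully augmented link and of every fundamental
shadow link.
\end{abstract}

\maketitle

\section{Introduction}

Among the oldest uses of the exponential formula is the enumeration of
covering spaces. Every finite cover is a disjoint union of connected
ones, and this ties the number $s_n(\Gamma)$ of subgroups of index $n$ in
a finitely generated group $\Gamma$ to the number
$h_n(\Gamma)=|\Hom(\Gamma,S_n)|$ of its actions on $n$ points; see
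\cite{Hall,DM,LS}. In dimension two, the resulting theory is very
precise. The free group $F_g$ of rank $g\ge2$ satisfies
$s_n(F_g)\sim n\,(n!)^{g-1}$ (cf.\ \cite{Dixon}), while for a closed
orientable surface of genus $g\ge2$ the corresponding expression is
$2n\,(n!)^{2g-2}$, by a theorem of M\"uller and Puchta \cite{MP}.
M\"uller \cite{Mu} treated free products of finite groups, and Liebeck
and Shalev \cite{LiSh} showed that, for a Fuchsian lattice $\Gamma$, the
{\it factorial growth rate}
\begin{equation}\label{eq:rate}
\lambda(\Gamma):=\lim_{n\to\infty}\frac{\log s_n(\Gamma)}{n\log n}
\end{equation}
exists and equals the coarea of $\Gamma$ divided by $2\pi$.

Much less is known in dimension three. There are results for certain
Seifert fibred spaces \cite{LM,BP}. The group of a hyperbolic
$3$-manifold of finite volume has a subgroup of finite index which maps
onto $F_2$ (see Agol \cite{Agol}), so that the upper limit in
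\eqref{eq:rate} is positive. The problem of deciding whether the limit
exists for lattices in $\operatorname{Isom}(\HH^3)$, and of computing it,
was taken up by Baik, Petri and Raimbault \cite[Sec.~1.1]{BPR}. They
observed that no linear relation with the volume can hold in general, and
they computed $\lambda$ for a non-cocompact lattice with torsion, the
reflection group of the regular ideal octahedron. To our knowledge, the
limit \eqref{eq:rate} has not been shown to exist for a single closed
hyperbolic $3$-manifold, and no asymptotic formula for $s_n$ has been
obtained for any lattice in $\operatorname{Isom}(\HH^3)$.

In this paper we supply both. We construct closed hyperbolic
$3$-manifolds whose groups map onto a free product $Q$ of cyclic groups in
such a way that {\it almost all\/} subgroups of index $n$ come from $Q$.
In particular, random covers of these manifolds do not look locally like
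$\HH^3$, in contrast to what Magee and Puder \cite{MaPu} proved for
surfaces. Moreover, we determine $s_n$ up to a factor $\exp(O(\sqrt n))$
for a class of cusped manifolds which contains all hyperbolic fully
augmented link complements and all fundamental shadow link complements.
We do not prove that \eqref{eq:rate} exists for {\it every} hyperbolic
$3$-manifold.

We phrase the reduction from subgroups to actions in terms of the
multisort exponential principle of Cameron,
Krattenthaler and M\"uller \cite{CKM}. We divide the sheets of a cover
into two sorts, according to whether or not they are moved by certain
distinguished loops, the {\it meridians}. Covers without sheets of the
second sort are precisely those which come from $Q$. The exponential
principle removes the condition of connectedness, and what remains is to
show that each sheet of the second sort reduces the number of covers by a
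power of $n$. This reduction occurs when two covers are glued along a
surface containing a meridian, since the gluing permutation is then
confined to a coset of a centraliser.

Several ingredients are taken from earlier work. Centraliser estimates
are also the basic tool of \cite{BPR}. Cutting and pasting along
thrice-punctured spheres goes back to Adams \cite{Adams}. Our building
blocks are those used by Agol and D.~Thurston \cite[Appendix]{Lack}, by
Purcell \cite{Pur}, and by Costantino and D.~Thurston \cite{CT}. The
zigzag by which the manifolds in Section~\ref{sec:main1} are closed up is
modelled on Mazur's curve \cite{Maz}.

Section~\ref{sec:setup} contains the definitions and the statements of our
results. Theorem~\ref{thm:closed}, on closed manifolds, is proved in
Section~\ref{sec:main1}, and Theorems~\ref{thm:cusped} and
\ref{thm:simple}, on cusped manifolds, are proved in
Section~\ref{sec:main2}. The lemmas needed for these proofs are collected
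in Sections~\ref{sec:aux1} and \ref{sec:aux2}. Section~\ref{sec:illust}
works out three examples.

\section{Set-up and main results}\label{sec:setup}

We write $\Z_q$ for the cyclic group of order $q$, and $p(n)$ for the
number of partitions of $n$. All asymptotic statements refer to
$n\to\infty$, the group being fixed. Our first main result concerns
closed manifolds.

\begin{theorem}\label{thm:closed}
Let $r\ge0$, $q_1,\dots,q_r\ge2$, and $g\ge30+10r$ be integers, and put
\[
Q:=\Z_{q_1}*\dots*\Z_{q_r}*F_g,\qquad
\delta:=\lfloor g/2\rfloor-14-5r\ge1.
\]
Then there are infinitely many closed orientable hyperbolic $3$-manifolds
$M$ such that $\pi_1M$ maps onto $Q$ and
\begin{equation}\label{eq:closed}
s_n(\pi_1M)=\big(1+O(n^{-\delta})\big)\,s_n(Q).
\end{equation}
For each of them, we have
\begin{equation}\label{eq:closed2}
s_n(\pi_1M)=\big(1+O(n^{-1})\big)\,n\,(n!)^{g-1}\prod_{j=1}^r
h_n(\Z_{q_j}).
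\end{equation}
\end{theorem}

An asymptotic formula for $h_n(\Z_q)$ is given in \cite{Wilf}; it implies
that $\log h_n(\Z_q)\sim(1-1/q)\,n\log n$. Thus the manifolds of
Theorem~\ref{thm:closed} satisfy
\[
\lambda(\pi_1M)=g-1+\sum_{j=1}^r\Big(1-\frac1{q_j}\Big),
\]
and these numbers represent every class of $\mathbb Q/\Z$. The theorem
has the following geometric consequence.

\begin{corollary}\label{cor:random}
Let $M$ be as in Theorem~{\em\ref{thm:closed}}. There is a constant $L$
such that, with probability $1-O(n^{-\delta})$, the cover of $M$ given by
a uniformly random subgroup of index $n$ has injectivity radius at most
$L$ at every point.
\end{corollary}

Next we describe the cusped manifolds, from which the closed ones will be
obtained by Dehn filling. Call a graph {\it polyhedral\/} if it is
simple, cubic, planar and $3$-connected; equivalently, if it is dual to a
simplicial triangulation of the sphere. Let $\Lambda_0$ be such a graph.
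By the Koebe--Andreev--Thurston theorem, its dual triangulation is the
nerve of a circle packing. The circles of the packing, together with the
circles through the three corners of each interstice, bound a
right-angled ideal polyhedron $P\subset\HH^3$; see \cite[Ch.~13]{Th} and
\cite[Sec.~2]{Pur}. This polyhedron has a {\it white} face for each face
of $\Lambda_0$, a triangular {\it shaded\/} face for each vertex, and an
ideal vertex for each edge.

The {\it block\/} of $\Lambda_0$ is the double of $P$ along its white
faces, with a fixed orientation. Its boundary consists of totally
geodesic thrice-punctured spheres $\Sigma_v$, one for each vertex $v$ of
$\Lambda_0$, and the punctures of $\Sigma_v$ correspond to the edges at
$v$. If $\Lambda_0=K_4$, then $P$ is the regular ideal octahedron, whose
volume we denote by $v_8=3.66\ldots$\,.

A {\it pattern} consists of

\smallskip
(P1) a finite graph $\Lambda$ all of whose components are polyhedral;

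(P2) a partition of the vertex set of $\Lambda$ into {\it pairs};

(P3) for each pair $\{v,v'\}$, a bijection between the edges at $v$ and
the edges at $v'$.

\smallskip\noindent
The {\it gluing graph\/} $\Delta$ of the pattern has the components of
$\Lambda$ as vertices and the pairs as edges; it may have loops and
multiple edges. We always require $\Delta$ to be connected, and we call
the rank $g$ of $\pi_1\Delta$ the {\it genus} of the pattern. Since every
component of $\Lambda$ has at least four vertices, we have $g\ge2$. The
bijections in (P3) string the edges of $\Lambda$ together into closed
chains, which we call {\it strands}.

Every bijection between the punctures of two oriented thrice-punctured
spheres is induced by a unique orientation-reversing isometry. Gluing the
blocks by these isometries, we obtain the {\it manifold $X$ of the
pattern}. A cusp cross-section in a block is a flat cylinder. If all
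these cylinders are given the same small circumference, then they fit
together to form one flat torus for each strand. Hence $X$ is a complete
orientable hyperbolic $3$-manifold of finite volume, whose cusps
correspond to the strands.

\begin{theorem}\label{thm:cusped}
Let $X$ be the manifold of a pattern of genus $g$ with $c$ strands. Then,
for all $n\ge1$,
\begin{equation}\label{eq:cusped}
s_n(F_g)\le s_n(\pi_1X)\le p(n)^c\,n\,(n!)^{g-1}.
\end{equation}
In particular, $s_n(\pi_1X)=(n!)^{g-1}\exp(O(\sqrt n))$ and
$\lambda(\pi_1X)=g-1$.
\end{theorem}

If $\Lambda$ consists of $b$ copies of $K_4$, then $X$ is called a {\it
fundamental shadow link complement\/}; these manifolds were introduced in
\cite{CT}. Here $g=b+1$ and $\vol X=2bv_8$, so that
Theorem~\ref{thm:cusped} gives $\lambda(\pi_1X)=\vol X/(2v_8)$, in
analogy with the Fuchsian case. Under a condition on the gluing graph,
this can be refined to an asymptotic formula.

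\begin{theorem}\label{thm:simple}
Let $X$ be a fundamental shadow link complement whose gluing graph has no
loops and no multiple edges. Then
\[
s_n(\pi_1X)\sim n\,(n!)^{\vol X/(2v_8)}.
\]
\end{theorem}

\section{Auxiliary results, I}\label{sec:aux1}

This section provides the reduction from subgroups to actions, some
estimates in $S_n$, and a presentation of $\pi_1X$. For $\sigma\in S_n$,
we write $\|\sigma\|$ for the number of points moved by $\sigma$. This
function is subadditive and invariant under conjugation, and
$\|\sigma^a\|\le\|\sigma\|$ for all $a\in\Z$.

Let $\Gamma$ be a finitely generated group, let
$m_1,\dots,m_c\in\Gamma$, and let $Q$ be the quotient of $\Gamma$ by the
normal closure of these elements. Denote by $h_{n,k}$ the number of
actions of $\Gamma$ on $\{1,\dots,n\}$ in which exactly $k$ points are
moved by at least one $m_i$. Denote by $s_{n,k}$ the number of subgroups
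of index $n$ whose coset action has this property. Then
$h_{n,0}=h_n(Q)$, $s_{n,0}=s_n(Q)$, and $h_{n,1}=0$.

\begin{lemma}[\sc Exponential formula]\label{lem:exp}
We have
\begin{equation}\label{eq:exp}
\sum_{n\ge0}\sum_{k=0}^n h_{n,k}\frac{z_1^{n-k}z_2^k}{n!}
=\exp\bigg(\sum_{n\ge1}\sum_{k=0}^n s_{n,k}\frac{z_1^{n-k}z_2^k}{n}\bigg).
\end{equation}
In particular, $s_{n,k}\le h_{n,k}/(n-1)!$. If $F_2$ is a free factor of
$Q$, then
\begin{equation}\label{eq:transfer}
s_n(Q)=\big(1+O(n^{-1})\big)\frac{h_n(Q)}{(n-1)!}
\quad\text{and}\quad
\frac{s_n(\Gamma)}{s_n(Q)}=1+O\bigg(\sum_{k\ge2}\frac{h_{n,k}}{h_n(Q)}\bigg).
\end{equation}
\end{lemma}

\begin{proof}
Consider the $2$-sort species which assigns to
$(\Omega^{(1)},\Omega^{(2)})$ the set of actions of $\Gamma$ on
$\Omega^{(1)}\amalg\Omega^{(2)}$ for which $\Omega^{(1)}$ is the set of
common fixed points of the $m_i$. Disjoint union of actions is natural and
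injective. An action preserves the parts of two given bipartitions if and
only if it preserves the four parts of their common refinement, which is
Axiom~(D1) of \cite{CKM}. By \cite[Theorem~1]{CKM}, the exponential
generating function of a species with such a composition is the
exponential of that of its indecomposable objects. Here these are the
transitive actions, and every subgroup of index $n$ is the stabiliser of
$1$ in exactly $(n-1)!$ transitive actions on $\{1,\dots,n\}$. This gives
\eqref{eq:exp}, and the inequality follows by comparing coefficients.

Two independent uniform permutations have a common invariant set of size
$j$ with probability at most $\binom nj^{-1}$. Summing over
$1\le j\le n/2$, we see that a random action of $Q$ is transitive with
probability $1-O(n^{-1})$. This is the first assertion in
\eqref{eq:transfer}. The second follows, because
$s_n(\Gamma)-s_n(Q)=\sum_{k\ge2}s_{n,k}$.
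\end{proof}

\begin{lemma}\label{lem:Sn}
Let $k\ge0$ and $q\ge1$ be integers.
\begin{itemize}
\item[(i)] At most $2^k$ conjugacy classes of $S_n$ consist of elements
with $\|\sigma\|=k$, and each has at least $(\sqrt n/3)^k$ elements.
\item[(ii)] At most $n^k$ elements of $S_n$ satisfy $\|\sigma\|\le k$.
\item[(iii)] At most $n^kh_n(\Z_q)$ elements of $S_n$ satisfy
$\|\sigma^q\|\le k$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $1\le k\le n$. A class as in (i) is determined by a
partition of $k$. Its elements have at most $k/2$ non-trivial cycles, so
their centralisers have order at most $(n-k)!\,k^{k/2}$. Since
$n!/(n-k)!\ge(n!)^{k/n}\ge(n/3)^k$, we obtain~(i). The number in (ii) is
at most $\binom nk k!$. For (iii), the set of points moved by $\sigma^q$
is $\sigma$-invariant. Hence $\sigma=\sigma_1\sigma_2$ with
$\sigma_1^q=1$ and $\|\sigma_2\|\le k$, and (ii) applies.
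\end{proof}

Now let $B$ be the block of a polyhedral graph $\Lambda_0$, with base
point in one of the two copies of $P$. Then $B$ deformation retracts onto
a graph with two vertices and one edge for each white face. For faces
$f,f'$ of $\Lambda_0$, let $x_{ff'}\in\pi_1B$ be the loop which leaves $P$
through $f$ and returns through $f'$. These loops generate $\pi_1B$, and
$x_{ff'}x_{f'f''}=x_{ff''}$.

If the edge $e$ separates $f$ from $f'$, then we call $m_e:=x_{ff'}$ the
{\it meridian} of $e$. It is defined up to inversion, and it represents
the core of the cusp cylinder of $e$. Joining $\Sigma_v$ to the base
point inside $P$, we identify $\pi_1\Sigma_v$ with the subgroup $A_v$
generated by the three meridians at $v$. With suitable signs and order,
the product of these three meridians is~$1$.

\begin{lemma}[\sc Generation of a block]\label{lem:gen}
If $T$ is a forest in $\Lambda_0$, then the meridians of the edges
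outside $T$ generate $\pi_1B$.
\end{lemma}

\begin{proof}
A forest does not separate the sphere. Any two faces $f,f'$ are therefore
joined by a path crossing only edges outside $T$, and $x_{ff'}$ is a
product of the corresponding meridians and their inverses.
\end{proof}

Let $X$ be the manifold of a pattern with $b$ blocks. For each pair
$\{v,v'\}$, taken in some order, the gluing map induces an isomorphism
$\theta:A_v\to A_{v'}$. If $e$ corresponds to $e'$ under (P3), then
$\theta(m_e)$ is conjugate to $m_{e'}^{\pm1}$. Let $\widetilde\Gamma$ be
the group generated by the groups of the blocks and one {\it letter} $t$
for each pair, subject to the relations
\begin{equation}\label{eq:rel}
tat^{-1}=\theta(a),\qquad a\in A_v.
\end{equation}
By van Kampen's theorem, $\pi_1X$ is obtained from $\widetilde\Gamma$ by
setting the letters in a spanning tree of $\Delta$ equal to~$1$. The
group $\widetilde\Gamma$ itself is the fundamental group of $X$ with the
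$b$ base points identified, so that
\begin{equation}\label{eq:tilde}
\widetilde\Gamma\cong\pi_1X*F_{b-1}.
\end{equation}
By Lemma~\ref{lem:gen}, the quotient of $\pi_1X$ by the normal closure of
all meridians is $\pi_1\Delta\cong F_g$.

Let $\rho:\widetilde\Gamma\to S_n$ be a homomorphism, and let $C_e$ be the
conjugacy class of $\rho(m_e)$. As every permutation is conjugate to its
inverse, $C_e$ depends only on the strand containing $e$. We call the
family $(C_e)$ the {\it type} of $\rho$. We shall count homomorphisms by
choosing their values step by step, making repeated use of the following
consequence of \eqref{eq:rel}.

\medskip
(C) {\it If $\rho(a)$ and $\rho(\theta(a))$ are known for some $a\in A_v$
and lie in the class $C$, then there are at most $n!/|C|$ possibilities
for $\rho(t)$.}

\begin{lemma}[\sc Adding a copy of $K_4$]\label{lem:K4}
Let $B$ be the block of a component $K_4$ with vertices $v_1,\dots,v_4$,
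and write $C_{il}$ for the class assigned to the edge $v_iv_l$. Let
$0\le j\le4$. Suppose that $v_1,\dots,v_j$ are paired with vertices
$v_1',\dots,v_j'$ of other components, with letters $t_1,\dots,t_j$, and
that $\rho$ is known on $A_{v_1'},\dots,A_{v_j'}$. Then, given the classes
appearing below, the number of possibilities for $\rho$ on $\pi_1B$ and
$t_1,\dots,t_j$ is at most
\[
\begin{cases}
|C_{23}|\,|C_{24}|\,|C_{34}|,&j=0,\\
n!\,|C_{23}|,&j=1,\\
n!\,\prod_{i=2}^j\big(n!/|C_{1i}|\big),&j\ge2.
\end{cases}
\]
If $j\ge1$ and $\rho(t_1)$ is known as well, the first factor $n!$ may be
omitted.
\end{lemma}

\begin{proof}
For $j=0$, apply Lemma~\ref{lem:gen} to the tree formed by the edges at
$v_1$. Let $j\ge1$. The choice of $\rho(t_1)$ determines $\rho$ on
$A_{v_1}$. By Lemma~\ref{lem:gen}, $A_{v_1}$ and $m_{v_2v_3}$ generate
$\pi_1B$, which settles the case $j=1$. For $2\le i\le j$, the meridian
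$m_{v_1v_i}$ lies in $A_{v_1}\cap A_{v_i}$. Thus $\rho$ is known on it and
on the corresponding element of $A_{v_i'}$, and (C) leaves at most
$n!/|C_{1i}|$ possibilities for $\rho(t_i)$. Finally, $\rho(t_2)$
determines $\rho$ on $A_{v_2}$, and $A_{v_1}$ and $A_{v_2}$ generate
$\pi_1B$, again by Lemma~\ref{lem:gen}.
\end{proof}

\section{Proofs of Theorem~\ref{thm:closed} and of
Corollary~\ref{cor:random}}\label{sec:main1}

We assemble a pattern from four kinds of {\it segments}. A segment has
two vertices which are not yet paired, its {\it entrance} $\ii$ and its
{\it exit\/} $\oo$.

A segment of kind I consists of two copies of $K_4$, on
$\{\ii,u_0,u_1,u_2\}$ and on $\{\oo,v_0,v_1,v_2\}$, with indices taken
modulo~$3$. We pair $u_j$ with $v_j$, using the bijection
\[
u_j\ii\mapsto v_jv_{j+1},\qquad
u_ju_{j+1}\mapsto v_jv_{j-1},\qquad
u_ju_{j-1}\mapsto v_j\oo.
\]
The twelve edges then form three chains from entrance to exit, namely
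\[
(\ii u_j,\ v_jv_{j+1},\ u_{j+1}u_{j+2},\ v_{j+2}\oo),\qquad j=0,1,2.
\]
A segment of kind II, III, or IV is a single $K_4$ on $\{\ii,\oo,u,v\}$,
in which $u$ is paired with $v$ as follows.
\[
\begin{array}{c|c|l|c}
\text{kind}&\text{images of }u\ii,\,u\oo,\,uv&\text{open chains}
&\text{closed chain}\\ \hline
\text{II}&vu,\ v\ii,\ v\oo&(\ii\oo),\ (\ii u,vu,v\oo),\ (\ii v,u\oo)
&\text{none}\\
\text{III}&v\oo,\ v\ii,\ vu&(\ii\oo),\ (\ii u,v\oo),\ (\ii v,u\oo)&(uv)\\
\text{IV}&v\ii,\ v\oo,\ vu&(\ii\oo),\ (\ii u,v\ii),\ (\oo u,v\oo)&(uv)
\end{array}
\]

Put $N:=\lfloor g/2\rfloor$. Form a {\it row} of $N$ segments of kind~I,
$g-2N$ segments of kind~II, and $r$ segments of kind~III, by pairing each
exit with the next entrance, with arbitrary bijections. Three chains run
through the whole row; we number them $1,2,3$.

Now add one segment of kind~IV. Pair its entrance with the exit of the
row so that $(\ii u,v\ii)$ joins chains $1$ and $2$. Pair its exit with
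the entrance of the row so that $(\oo u,v\oo)$ joins chains $2$ and $3$.
Its edge $\ii\oo$ then leads from the end of chain $3$ to the beginning of
chain $1$. The resulting pattern has one {\it long strand}, which runs
forwards along chain~$1$, backwards along chain~$2$, and forwards along
chain~$3$. The only other strands are the $r+1$ {\it short strands}
$(uv)$ in the segments of kinds III and IV.

Let $X$ be the manifold of this pattern. On each cusp torus, choose a
{\it longitude}, that is, a simple closed curve running once through each
cylinder of the strand. Together with the meridian, it forms a basis of
the fundamental group of the torus. We denote these bases by $(\ell,m)$
for the long strand, by $(\ell_0,m_0)$ for the short strand of kind~IV,
and by $(\ell_j,m_j)$, $1\le j\le r$, for those of kind~III. For a
positive integer $a$ coprime to $q_1\cdots q_r$, let $M_a$ be the closed
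orientable manifold obtained from $X$ by Dehn filling along the slopes
\begin{equation}\label{eq:slopes}
\ell m^a,\qquad \ell_0m_0^a,\qquad \ell_j^{q_j}m_j^a\quad(1\le j\le r).
\end{equation}
Thurston's Dehn filling theorem \cite[Ch.~5 and 6]{Th} states that all
fillings avoiding a finite set of slopes on each cusp are hyperbolic, and
that their volumes are smaller than $\vol X$ and tend to $\vol X$ as all
slopes tend to infinity. Hence $M_a$ is hyperbolic for large $a$, and, by
Mostow rigidity, infinitely many different manifolds arise. We fix such
an $a$, and we put $\Gamma:=\pi_1M_a$.

Choose the spanning tree of $\Delta$ which consists of the pairs
$\{u_0,v_0\}$ in the segments of kind~I and of all pairs joining two
segments, except for the pair containing the entrance of the row. Let $z$
be the letter of this last pair. The other remaining letters are $g$
letters in the segments of kinds I and II, letters $t_1,\dots,t_r$ in
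those of kind~III, and a letter $t_0$ in that of kind~IV. Let
$Y\le\Gamma$ be generated by the images of the block groups and letters
of the row, and let $R\le\Gamma$ be the image of the block group of
kind~IV.

\begin{lemma}\label{lem:filled}
\begin{itemize}
\item[(i)] The group $\Gamma$ is generated by $Y$ and $z$.
\item[(ii)] There is an element $y\in Y$ such that $yz$ is a product of
three conjugates of elements of $R$.
\item[(iii)] The quotient of $\Gamma$ by the normal closure of $m$ is
isomorphic to $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
A closed curve in $X$ is represented, up to conjugacy, by a word which
alternates between elements of the block groups it visits and the letters
of the spheres it crosses. We orient the last pair so that passing from
the segment of kind~IV into the entrance of the row contributes $z$.

The curve $\ell_0m_0^a$ stays in the segment of kind~IV and crosses
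$\Sigma_u=\Sigma_v$ exactly once. Since it is trivial in $\Gamma$, we
have $t_0\in R$. By Lemma~\ref{lem:gen}, $R$ is generated by the images of
$A_{\ii}$ and $A_{\oo}$, and these lie in $\langle Y,z\rangle$ by
\eqref{eq:rel}. This proves (i).

The curve $\ell m^a$ runs once along the long strand. Consequently, its
filling relation has the form
\begin{equation}\label{eq:long}
y_1\,r_1\,y_2\,(z^{-1}r_2z)\,y_3\,r_3\,z=1,
\end{equation}
where $y_1,y_2,y_3\in Y$ come from the three chains, and
$r_1,r_2,r_3\in\langle R,t_0\rangle=R$ come from the three visits to the
segment of kind~IV. Thus (ii) holds with $y=y_1y_2y_3$.

In a segment of kind III or IV, the edges $u\ii$ and $u\oo$ belong to the
long strand. The relation at $u$ therefore shows that
\begin{equation}\label{eq:short}
\text{each $m_j$ is a product of two conjugates of $m^{\pm1}$.}
\end{equation}
Hence killing $m$ kills all block groups, and leaves the free group on the
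remaining letters modulo the images of \eqref{eq:slopes}. The short
strands give the relations $t_0=1$ and $t_j^{q_j}=1$ for $1\le j\le r$.
Relation \eqref{eq:long} then expresses $z$ in terms of the other letters,
and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~{\em\ref{thm:closed}}]
Let $C$ be a conjugacy class of $S_n$ whose elements move $k$ points. We
count the homomorphisms $\rho:\Gamma\to S_n$ with $\rho(m)\in C$,
proceeding along the row. There are at most $|C|^2$ possibilities for
$\rho$ on the group $A_{\ii}$ of the first entrance. Suppose that $\rho$
is known at the entrance of some segment. We bound the number of its
extensions to the block groups and letters of that segment; any such
extension determines $\rho$ at the next entrance.

\smallskip
{\it Kind I.} Apply Lemma~\ref{lem:K4} to the first block with $j=1$, and
to the second block with $j=3$. In both cases, $\rho$ is already known at
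one vertex of the block, so that the first factor $n!$ is omitted. The
number of extensions is at most $|C|\cdot(n!/|C|)^2=(n!)^2/|C|$.

\smallskip
{\it Kind II.} The choice of $\rho(m_{u\oo})\in C$ determines $\rho$ on
the block group, and then (C) applies to the letter. The number of
extensions is at most $|C|\cdot n!/|C|=n!$.

\smallskip
{\it Kind III.} Again there are at most $|C|$ possibilities on the block
group. The longitude $\ell_j$ is represented by the product of
$t_j^{\pm1}$ with an element of this group, so it remains to choose
$\rho(\ell_j)$. By \eqref{eq:slopes} and \eqref{eq:short}, we have
$\|\rho(\ell_j)^{q_j}\|\le\|\rho(m_j)\|\le2k$. By
Lemma~\ref{lem:Sn}(iii), the number of extensions is at most
$|C|\,n^{2k}h_n(\Z_{q_j})$.

\smallskip
Since $h_n(Q)=(n!)^g\prod_jh_n(\Z_{q_j})$, there are altogether at most
\begin{equation}\label{eq:row}
h_n(Q)\,|C|^{2+r-N}\,n^{2rk}
\end{equation}
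possibilities for the restriction of $\rho$ to $Y$.

By Lemma~\ref{lem:filled}(i), only $\rho(z)$ remains to be chosen. In the
segment of kind~IV, all edges at $\ii$ and $\oo$ belong to the long
strand. Thus $\rho(A_{\ii})$ is generated by three elements of $C$ with
product~$1$. A point moved by one of them is moved by at least two, so
that $\rho(A_{\ii})$ moves at most $3k/2$ points. The same is true of
$\rho(A_{\oo})$. Both groups contain $\rho(m_{\ii\oo})$, whence $\rho(R)$
moves at most $3k/2+3k/2-k=2k$ points. Lemma~\ref{lem:filled}(ii) now
gives $\|\rho(yz)\|\le6k$. As $\rho(y)$ is known, Lemma~\ref{lem:Sn}(ii)
leaves at most $n^{6k}$ possibilities for $\rho(z)$.

We apply Lemma~\ref{lem:exp} to $\Gamma$ and the single element $m$; by
Lemma~\ref{lem:filled}(iii), the quotient is $Q$. Multiplying
\eqref{eq:row} by $n^{6k}$, summing over $C$, and using
Lemma~\ref{lem:Sn}(i) together with $N>r+2$, we find that
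\[
\frac{h_{n,k}}{h_n(Q)}
\le2^k\Big(\frac{\sqrt n}3\Big)^{(2+r-N)k}n^{(6+2r)k}
\le\big(2\cdot3^N\,n^{-\delta/2}\big)^k.
\]
The sum of the right-hand side over $k\ge2$ is $O(n^{-\delta})$. Both
\eqref{eq:closed} and \eqref{eq:closed2} now follow from
\eqref{eq:transfer}.
\end{proof}

\begin{proof}[Proof of Corollary~{\em\ref{cor:random}}]
Since $H_3(\pi_1M;\mathbb Q)\ne0=H_3(Q;\mathbb Q)$, the kernel of
$\pi_1M\to Q$ is non-trivial. Let $\gamma$ be a closed geodesic
representing a non-trivial element of it. By \eqref{eq:closed}, a random
subgroup of index $n$ contains the kernel with probability
$1-O(n^{-\delta})$. In this event all lifts of $\gamma$ are closed, and
every point of the cover lies on a non-contractible loop of length at most
$\operatorname{length}(\gamma)+2\operatorname{diam}(M)$.
\end{proof}

\section{Auxiliary results, II}\label{sec:aux2}

For a general pattern, the classes $C_e$ may have very different sizes,
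and the meridians to be chosen first have to depend on the type. The first
lemma below reduces the problem to one block, and the second provides the
required choice.

\begin{lemma}[\sc Merging of blocks]\label{lem:merge}
The manifold of a pattern of genus $g$ is also the manifold of a pattern
of genus $g$ whose graph $\Lambda$ is connected.
\end{lemma}

\begin{proof}
Let $\{v,v'\}$ be a pair meeting two components. The gluing isometry maps
the two shaded triangles of $\Sigma_v$ to those of $\Sigma_{v'}$, and so it
attaches each half of the one block to a half of the other. Since all
dihedral angles are right, the white faces along these triangles merge in
pairs. The union of the two blocks is therefore the block of the graph
obtained by deleting $v$ and $v'$ and joining the loose edges according to
(P3). This graph is dual to a connected sum of two simplicial
triangulations of the sphere, and hence is polyhedral. The effect on
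$\Delta$ is the contraction of an edge which is not a loop, and the claim
follows by induction.
\end{proof}

\begin{lemma}\label{lem:weights}
Consider a pattern with connected graph $\Lambda$, and let $w_e\ge0$ be
edge weights which are constant on strands. For a vertex $v$, let
$\widehat w_v$ be the largest weight of an edge at $v$. Fix a pair
$\{u,u'\}$, let $e_1,e_2$ be two lightest edges at $u$, and let $w_0$ be
the weight of the edge $uu'$ if it exists, and $0$ otherwise. Let $T$ be
a spanning tree of maximum weight of the connected graph
$\Lambda':=\Lambda-\{u,u'\}$. Then
\begin{equation}\label{eq:weights}
w_{e_1}+w_{e_2}-w_0+\sum_{e\in E(\Lambda')-E(T)}w_e
-\frac12\sum_{v\in V(\Lambda')}\widehat w_v\le0.
\end{equation}
\end{lemma}

\begin{proof}
Given $s\ge0$, call an edge {\it heavy} if its weight exceeds $s$. Paired
vertices meet equally many heavy edges. Let $d$ be this number for $u$
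and $u'$, and let $\varepsilon$ be $1$ if $uu'$ is a heavy edge, and $0$
otherwise. Let $H$ be the graph whose vertices are those vertices of
$\Lambda'$ which meet a heavy edge of $\Lambda$, and whose edges are the
heavy edges of $\Lambda'$. By the maximality of $T$, the heavy edges of $T$
form a spanning tree in each component of $H$. Hence the number of heavy
edges of $\Lambda'$ outside $T$ is the cycle rank $\beta(H)$. It follows
that the left-hand side of \eqref{eq:weights} equals
$\int_0^\infty\Phi(s)\,ds$, where
\[
\Phi(s):=\max(d-1,0)-\varepsilon+\beta(H)-\tfrac12|V(H)|.
\]
Since $V(H)$ is a union of pairs, $\Phi(s)$ is an integer. It therefore
suffices to show that $\Phi(s)<1$.

For a component $K$ of $H$, put $\partial_K:=3|V(K)|-2|E(K)|$. This is at
least the number of edges of $\Lambda$ leaving $V(K)$, so that
$\partial_K\ge3$ by $3$-connectedness. We have
\begin{equation}\label{eq:Phi}
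\Phi(s)=\max(d-1,0)-\varepsilon+\sum_K\Big(1-\frac{\partial_K}2\Big),
\end{equation}
and each summand is at most $-1/2$.

If $d\le1$, then $\Phi(s)\le0$. If $d\ge2$, then $H$ is non-empty,
because $\Lambda$ is simple. Thus $\Phi(s)\le1/2$ unless $d=3$ and
$\varepsilon=0$. In this last case $u$ and $u'$ are non-adjacent, and six
heavy edges join them to $H$. If $H$ is connected, then $\partial_H\ge6$
and $\Phi(s)\le0$. If $H$ has two components $K_1,K_2$, then some edge of
the connected graph $\Lambda'$ leaves $V(K_1)$. Hence
$\partial_{K_1}+\partial_{K_2}\ge7$ and $\Phi(s)\le1/2$. If $H$ has at
least three components, then \eqref{eq:Phi} gives
$\Phi(s)\le2-3/2=1/2$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:cusped} and \ref{thm:simple}}
\label{sec:main2}

\begin{proof}[Proof of Theorem~{\em\ref{thm:cusped}}]
The lower bound in \eqref{eq:cusped} holds because $\pi_1X$ maps onto
$F_g$. There are $p(n)^c$ types. In view of Lemma~\ref{lem:exp}, the upper
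bound will follow once we show that at most $(n!)^g$ homomorphisms
$\rho:\pi_1X\to S_n$ have a given type $(C_e)$.

By Lemma~\ref{lem:merge}, we may assume that $\Lambda$ is connected. Then
there are exactly $g$ pairs, and $\pi_1X=\widetilde\Gamma$. Put
$w_e:=\log|C_e|$, and adopt the notation of Lemma~\ref{lem:weights}. We
choose $\rho$ in four steps.

First, we choose $\rho(m_{e_1})$ and $\rho(m_{e_2})$, in at most
$\exp(w_{e_1}+w_{e_2})$ ways. This determines $\rho$ on $A_u$.

Second, we choose the image of the letter of $\{u,u'\}$, which determines
$\rho$ on $A_{u'}$. This can be done in at most $n!\exp(-w_0)$ ways.
Indeed, if $uu'$ is an edge, then $m_{uu'}\in A_{u'}$ and the element
corresponding to it under the gluing both lie in $A_u$, so that (C)
applies.

Third, we choose $\rho(m_e)$ for each edge $e$ of $\Lambda'$ outside $T$,
in at most $\exp(w_e)$ ways. Now $\rho$ is known on the meridians of all
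edges of $\Lambda$ outside $T$, and hence, by Lemma~\ref{lem:gen}, on the
whole block group.

Fourth, for each of the other $g-1$ pairs $\{v,v'\}$, we apply (C) to a
heaviest edge at $v$. Since $\widehat w_v=\widehat w_{v'}$, this leaves at
most $n!\exp(-\frac12(\widehat w_v+\widehat w_{v'}))$ images for its
letter.

The product of all these bounds is $(n!)^g$ times the exponential of the
left-hand side of \eqref{eq:weights}, and so is at most $(n!)^g$. The last
assertion of the theorem follows from $s_n(F_g)\sim n\,(n!)^{g-1}$ and
$\log p(n)=O(\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Theorem~{\em\ref{thm:simple}}]
We use the familiar device of averaging over orderings. Let $b$ be the
number of blocks, let $c$ be the number of strands, and fix a type
$(C_e)$. By hypothesis, each block $B$ has four distinct neighbours in
$\Delta$, all different from $B$. Given a linear order of the blocks,
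number the vertices $v_1,\dots,v_4$ of $B$ in the order of the
corresponding neighbours, and let $j(B)$ be the number of neighbours
preceding $B$. Then $\sum_Bj(B)=2b$. Applying Lemma~\ref{lem:K4} to the
blocks in turn, we see that the number of homomorphisms
$\widetilde\Gamma\to S_n$ of the given type is at most
\begin{equation}\label{eq:order}
(n!)^{2b}\prod_e|C_e|^{\alpha_e},
\end{equation}
with exponents $\alpha_e\in\{-1,0,1\}$ depending on the order. For
$j(B)=0,1,2,3,4$, the exponents of the six edges of $B$ add up to
$3,1,-1,-2,-3$, respectively.

If the order is uniformly random, then $j(B)$ and the numbering of the
vertices of $B$ are independent and uniformly distributed. Every
$\alpha_e$ therefore has expectation
\[
\frac16\cdot\frac{3+1-1-2-3}5=-\frac1{15}.
\]
We take the geometric mean of \eqref{eq:order} over all orders, retain one
edge from each strand, and sum over all types. By \eqref{eq:tilde}, the
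result is
\[
(n!)^{b+1}=h_n(F_{b+1})\le h_n(\pi_1X)
\le(n!)^{b+1}\Big(\sum_C|C|^{-1/15}\Big)^c,
\]
where $C$ runs through the conjugacy classes of $S_n$. By
Lemma~\ref{lem:Sn}(i), the last sum is $1+O(n^{-1/15})$.
Lemma~\ref{lem:exp}, applied to the meridians, now yields
$s_n(\pi_1X)\sim s_n(F_{b+1})\sim n\,(n!)^b$. Since $\vol X=2bv_8$, this
is the assertion.
\end{proof}

\section{Illustrations: Three examples}\label{sec:illust}

The first two examples concern the cusped manifolds; the first also shows
that the factor $p(n)^c$ in \eqref{eq:cusped} cannot always be replaced by
$1+o(1)$. The third makes Theorem~\ref{thm:closed} explicit in two cases.

\begin{example}[\sc Fully augmented links]
Let $X$ be the complement of a hyperbolic fully augmented link in $S^3$
with $g$ crossing circles. The standard decomposition of $X$ into two
right-angled ideal polyhedra (see \cite[Appendix]{Lack} and
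\cite[Sec.~2]{Pur}) shows that cutting along the $g$ crossing discs leaves
a single block. Hence $X$ is the manifold of a pattern of genus $g$, and
\[
s_n(\pi_1X)=(n!)^{g-1}\exp\big(O(\sqrt n)\big).
\]
For the Borromean rings we have $g=2$ and $c=3$. Deleting any one of the
three components gives an epimorphism onto $F_2$, and an action which
factors through two of these factors through the group $\Z$ of the
remaining component. Therefore
\[
(3-o(1))\,n\cdot n!\le s_n(\pi_1X)\le p(n)^3\,n\cdot n!.
\]
\end{example}

\begin{example}[\sc Ten octahedra]
Take five copies of $K_4$ with gluing graph $K_5$, and choose the ten
bijections in (P3) arbitrarily. The manifold $X$ is tessellated by ten
regular ideal octahedra. Whatever the bijections and the number of cusps,
Theorem~\ref{thm:simple} gives $s_n(\pi_1X)\sim n\,(n!)^5$.
\end{example}

\begin{example}[\sc Closed manifolds]
For $r=0$ and $g=30$, the pattern of Section~\ref{sec:main1} has $31$
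blocks and two strands. Its fillings provide infinitely many closed
hyperbolic $3$-manifolds $M$ of volume less than $62v_8$ with
\[
s_n(\pi_1M)\sim n\,(n!)^{29}.
\]
For $r=1$, $q_1=2$, and $g=40$, the factor $h_n(\Z_2)$ in
\eqref{eq:closed2} is the number of solutions of $\sigma^2=1$ in $S_n$.
Inserting its asymptotics (cf.\ \cite{Wilf}), we obtain closed hyperbolic
$3$-manifolds with
\[
s_n(\pi_1M)\sim\frac n{\sqrt2}\,(n!)^{39}\,n^{n/2}
\exp\Big(-\frac n2+\sqrt n-\frac14\Big),
\]
and thus with $\lambda(\pi_1M)=79/2$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Adams} C.\,C. Adams, Thrice-punctured spheres in hyperbolic
$3$-manifolds, {\it Trans.\ Amer.\ Math.\ Soc.} {\bf 287} (1985),
645--656.

\bibitem{Agol} I. Agol, The virtual Haken conjecture (with an appendix by
I.~Agol, D.~Groves and J.~Manning), {\it Doc.\ Math.} {\bf 18} (2013),
1045--1087.

\bibitem{BPR} H. Baik, B. Petri and J. Raimbault, Subgroup growth of
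right-angled Artin and Coxeter groups, {\it J. London Math.\ Soc.} (2)
{\bf 101} (2020), 556--588; arXiv:1805.03893.

\bibitem{BP} E. Baker and B. Petri, Statistics of finite degree covers of
torus knot complements, {\it Ann.\ H. Lebesgue} {\bf 6} (2023),
1213--1257.

\bibitem{CKM} P.\,J. Cameron, C. Krattenthaler and T.\,W. M\"uller,
Decomposable functors and the exponential principle, II, {\it S\'eminaire
Lotharingien Combin.} {\bf 61A} (2010), Article~B61Am.

\bibitem{CT} F. Costantino and D. Thurston, $3$-manifolds efficiently
bound $4$-manifolds, {\it J. Topol.} {\bf 1} (2008), 703--745.

\bibitem{Dixon} J.\,D. Dixon, The probability of generating the symmetric
group, {\it Math.\ Z.} {\bf 110} (1969), 199--205.

\bibitem{DM} A. Dress and T.\,W. M\"uller, Decomposable functors and the
exponential principle, {\it Adv.\ in Math.} {\bf 129} (1997), 188--221.

\bibitem{Hall} M. Hall, Jr., Subgroups of finite index in free groups,
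{\it Canad.\ J. Math.} {\bf 1} (1949), 187--190.

\bibitem{Lack} M. Lackenby, The volume of hyperbolic alternating link
complements (with an appendix by I.~Agol and D.~Thurston), {\it Proc.\
London Math.\ Soc.} (3) {\bf 88} (2004), 204--224.

\bibitem{LiSh} M.\,W. Liebeck and A. Shalev, Fuchsian groups, coverings
of Riemann surfaces, subgroup growth, random quotients and random walks,
{\it J. Algebra} {\bf 276} (2004), 552--601.

\bibitem{LM} V. Liskovets and A. Mednykh, Enumeration of subgroups in the
fundamental groups of orientable circle bundles over surfaces, {\it
Comm.\ Algebra} {\bf 28} (2000), 1717--1738.

\bibitem{LS} A. Lubotzky and D. Segal, {\it Subgroup Growth}, Progress in
Mathematics, vol.~212, Birkh\"auser, Basel, 2003.

\bibitem{MaPu} M. Magee and D. Puder, The asymptotic statistics of random
covering surfaces, {\it Forum Math.\ Pi} {\bf 11} (2023), Paper~e15.

\bibitem{Maz} B. Mazur, A note on some contractible $4$-manifolds, {\it
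Ann.\ of Math.} (2) {\bf 73} (1961), 221--228.

\bibitem{Mu} T.\,W. M\"uller, Subgroup growth of free products, {\it
Invent.\ Math.} {\bf 126} (1996), 111--131.

\bibitem{MP} T.\,W. M\"uller and J.-C. Puchta, Character theory of
symmetric groups and subgroup growth of surface groups, {\it J. London
Math.\ Soc.} (2) {\bf 66} (2002), 623--640.

\bibitem{Pur} J.\,S. Purcell, An introduction to fully augmented links,
in: Contemporary Mathematics, vol.~541, Amer.\ Math.\ Soc., Providence,
RI, 2011, 205--220.

\bibitem{Th} W.\,P. Thurston, {\it The Geometry and Topology of
Three-Manifolds}, lecture notes, Princeton University, 1978--1981.

\bibitem{Wilf} H.\,S. Wilf, The asymptotics of $e^{P(z)}$ and the number
of elements of each order in $S_n$, {\it Bull.\ Amer.\ Math.\ Soc.}
{\bf 15} (1986), 228--232.

\end{thebibliography}
\end{document}
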